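\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\be}{\mathbf e}
\newcommand{\Zt}[1]{Z^{(#1)}_{\mathrm{top}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\Sing}{Sing}

\title[The holomorphy conjecture for surfaces]{The holomorphy conjecture for surfaces:\\
isolated counterexamples and\\ weighted Lê-Yomdin singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

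\begin{document}

\begin{abstract}
The holomorphy conjecture is disproved in three variables, the least possible number, both for
topological and for Igusa zeta functions. An explicit isolated surface singularity violating it
is given for every even order $\ell\geq4$. The simplest one is
$(z^2+x^2y+y^4)^2+y^9+xy^8+x^{10}$, with $\ell=6$. It follows that in four or more variables the
conjecture fails for Lê-Yomdin singularities, for every even order.

In the positive direction, the conjecture for topological zeta functions is extended from
Lê-Yomdin to weighted Lê-Yomdin surface singularities, except in one explicit case, which
requires an even weight and an order divisible by four.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The holomorphy conjecture of Denef~\cite[Conjecture 4.4.2]{D1} predicts that the monodromy of a
polynomial $f\in\ZZ[x_1,\dots,x_n]$ controls the characters which matter in its $p$-adic
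integrals. For a character $\alpha$ of $\ZZ_p^\times$ of order $\ell>1$, set
\[
Z_p(f,\alpha,s)=\int_{\ZZ_p^n}\alpha(\ac f)\,|f|^s\,|dx|,
\]
and let $Z_p(f,\alpha,s)_0$ be the same integral over $(p\ZZ_p)^n$. Suppose that no monodromy
eigenvalue of $f$, at any point of $f^{-1}(0)$, has order divisible by $\ell$. The conjecture
says that these functions are then holomorphic on $\CC$ for almost all $p$. Its topological
version says that the twisted topological zeta function $\Zt{\ell}(f,s)_0$ of Denef and
Loeser~\cite{DL1} vanishes. This version makes sense for any analytic germ.

Veys proved the conjecture for curves~\cite{V1}. In three variables it is known for homogeneous
polynomials~\cite{RV}, for surfaces which are general for a toric idealistic cluster~\cite{LV},
for nondegenerate surfaces~\cite{CIL}, and for the suspensions $g(x,y)+z^k$ with
$k\geq3$~\cite{DV}. Recently Artal Bartolo, González Pérez, González Villa and León
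Cardenal~\cite{AGGL} proved the topological version for $g(x,y)+z^2$, hence for all double points
of surfaces, and for Lê-Yomdin surface singularities. The latter family has been a frequent
source of counterexamples to other conjectures, so their theorem is evidence for the general case.

This paper shows that the general case is false, already for isolated surface singularities.

\begin{mainthm}\label{A}
Let $d\geq9$, let $\epsilon\in\{0,1\}$ be such that $d+\epsilon$ is odd, let $c\in\CC^*$, and set
\[
f=y^\epsilon(z^2+x^2y+y^4)^2+y^d+xy^{d-1}+cx^{d+1},\qquad u=2ds+d-\epsilon+1.
\]
Let $\ell>2$ divide $2d$ but not $d$.
\begin{enumerate}
\item The origin is an isolated singular point of $f$, and no eigenvalue of its monodromy has
order divisible by $\ell$.
\item $\Zt{\ell}(f,s)_0=-1/u^2$.
\item Let $c\in\ZZ$. For almost all primes $p\equiv1\bmod\ell$ and all $\alpha$ of order $\ell$,
\[
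Z_p(f,\alpha,s)_0=\eta(-1)\,\mathcal J\,\frac{(p-1)^2}{p^3}\,\frac{p^u}{(p^u-1)^2},
\]
where $\eta$ is the Legendre symbol and $\mathcal J=\sum_{t\in\FF_p}\eta(t)\alpha(1-t)\neq0$.
\item For all but finitely many $c$, the surface $f=0$ is smooth outside the origin. If such a
$c$ is an integer, then $Z_p(f,\alpha,s)-Z_p(f,\alpha,s)_0$ is constant for almost all $p$.
\end{enumerate}
\end{mainthm}

Every even $\ell\geq4$ occurs: take for $d$ a large odd multiple of $\ell/2$. For $d=9$ the
multiplicity is $4$ and the order of each eigenvalue divides $9$ or $160$, while
\[
\Zt{6}(f,s)_0=\frac{-1}{(18s+10)^2}.
\]
Together with~\cite{V1}, this shows that the conjecture holds in $n$ variables if and only if
$n\leq2$. The motivic version fails too, since it specializes to the topological one.

The idea is that, near $z^2+x^2y+y^4=0$, the function $f$ behaves like the suspension by two
points of a function on a $D_5$ surface singularity. The proof for suspensions
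in~\cite[Lemma 6.17]{AGGL} uses that two bamboos at a vertex of a plane curve graph have coprime
determinants. The $D_5$ graph has two bamboos of determinant $2$ at the same vertex.

The theorem of~\cite{AGGL} on Lê-Yomdin surfaces can nevertheless be extended in the weighted
direction proposed there. The terminology is explained in Definition~\ref{def:wly}.

\begin{mainthm}\label{B}
Let $F$ be a weighted Lê-Yomdin surface singularity, and suppose that no eigenvalue of its
monodromy has order divisible by $\ell>1$. If $4\mid\ell$, assume moreover that the weighted
tangent cone has no dihedral point of multiplicity divisible by $4$. Then $\Zt{\ell}(F,s)_0=0$.
\end{mainthm}

The additional assumption always holds if the weights are odd. The weights $(1,1,1)$
give~\cite[Theorem 9.5]{AGGL}. Finally, neither of the two holomorphy theorems of~\cite{AGGL}
extends to higher dimension.

\begin{maincor}\label{C}
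For every $n\geq4$ and every even $\ell\geq2$ there is a Lê-Yomdin singularity $F$ in $n$
variables with no eigenvalue of order divisible by $\ell$ and with $\Zt{\ell}(F,s)_0\neq0$. It can
be chosen superisolated if $\ell>2$. The conjecture also fails for the suspension by two points
of some isolated surface singularity.
\end{maincor}

Section~\ref{s1} collects the formulas that we need. Theorem~\ref{A} is proved in \S\ref{s2} and
\S\ref{s3}, Theorem~\ref{B} in \S\ref{s4}, and Corollary~\ref{C} in \S\ref{s5}. In \S\ref{s6} we
discuss the origin of the methods and the cases which are left open.

\section{Denef-Loeser zeta functions, monodromy and Newton polyhedra}\label{s1}

\subsection{Formulas in terms of embedded resolutions}
Let $\pi:Y\to\CC^n$ be a proper birational map with $Y$ smooth. Let $\bigcup E_i$ be a simple
normal crossing divisor supporting the divisors $\sum N_iE_i$ of $f\circ\pi$ and
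$\sum(\nu_i-1)E_i$ of $\pi^*dx$. Components with $N_i=0$ are allowed. With
$E_I^\circ=\bigcap_{i\in I}E_i\setminus\bigcup_{j\notin I}E_j$, the function
\begin{equation}\label{eq:res}
\Zt{\ell}(f,s)_0=\sum_{I:\ \ell\mid N_i\ \forall i\in I}
\frac{\chi(E_I^\circ\cap\pi^{-1}(0))}{\prod_{i\in I}(N_is+\nu_i)}
\end{equation}
does not depend on these choices~\cite{DL1,DL2}.

The same formula defines a local term $Z^{(\ell)}_q$ at each point $q$ of a partial resolution,
endowed with the pull-backs of $f$ and $dx$. It depends only on the analytic germ at $q$, and the
function and the form may be multiplied by units. If $\rho$ is a further modification, then
\begin{equation}\label{eq:strat}
Z^{(\ell)}_q=\int_{\rho^{-1}(q)}Z_o^{(\ell)}\,d\chi(o).
\end{equation}
This is the stratification principle, see~\cite{ACLM}, and~\cite{V2} for singular ambient spaces.

\subsection{Monodromy and the behavior at infinity}
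Let $\zeta_f(t)=\prod_i\det(1-t\Psi\mid H^i)^{(-1)^i}$, where $\Psi$ is the monodromy on the
cohomology $H^*$ of the Milnor fiber at $0$. Write $\zeta_f(t)=\prod_j(1-t^j)^{e_j}$.

\begin{lemma}\label{lem:inf}
We have $\lim_{s\to\infty}s\,\Zt{\ell}(f,s)_0=\sum_{\ell\mid j}e_j/j$. If
$\Zt{\ell'}(f,s)_0=O(s^{-2})$ for all multiples $\ell'$ of $\ell$, then no root of unity of order
divisible by $\ell$ is a zero or a pole of $\zeta_f$.
\end{lemma}

\begin{proof}
Use a resolution with all $N_i>0$. A'Campo's formula~\cite{AC} says that
$e_j=\sum_{N_i=j}\chi(E_i^\circ\cap\pi^{-1}(0))$, so the limit follows from~\eqref{eq:res}. Under
the hypothesis, descending induction on $j$ gives $e_j=0$ for all multiples $j$ of $\ell$.
\end{proof}

\subsection{A sum over cones}
Let $\Lambda\supset\ZZ^n$ be a lattice in $\QQ^n$. The toric variety of the positive orthant is a
quotient of $\CC^n$ by a finite diagonal group. Let $f$ be a polynomial function on it, and let
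$\omega=x^{\nu^0}dx/x$ be a monomial form with $\nu^0_i>0$. We consider two situations:
\begin{itemize}
\item[(a)] $X$ is the whole toric variety, with the form $\omega$;
\item[(b)] $\Lambda=\ZZ^n$ and $X=\{h=0\}$ is a smooth hypersurface through $0$, not contained
in a coordinate hyperplane, with the form $\omega/dh$.
\end{itemize}
We describe (b); for (a), omit all references to $h$.

For $v\in\RR^n_{>0}$, let $v(h)$ be the least $v$-weight of a monomial of $h$, and similarly for
$f$. Set
\[
N(v)=v(f),\qquad \nu(v)=\langle\nu^0,v\rangle-v(h).
\]
Let $S$ and $T$ be the sets of monomials of least weight in $h$ and in $f$. The vectors with given
$S$ and $T$ form a relatively open cone $\sigma$, with initial forms $h_\sigma$ and $f_\sigma$. We
keep only the cones with $|S|\geq2$. Let $\Lambda_\sigma$ be the lattice of those $v\in\Lambda$
for which the monomials of $S$ have equal weights, and so do those of $T$. It spans the same space
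as $\sigma$. We extend $N$ and $\nu$ linearly from $\sigma$ to this space.

\begin{defn}
The cone $\sigma$ is \emph{$\ell$-divisible} if $N(\Lambda_\sigma)\subset\ell\ZZ$.
\end{defn}

Let $U_\sigma$ be the subset $\{h_\sigma=0,\ f_\sigma\neq0\}$ of the torus, modulo the subtorus
$\Lambda_\sigma\otimes\CC^*$. Let $J_\sigma=\int_\sigma\exp(-N(v)s-\nu(v))\,dv$, with $dv$
normalized by $\Lambda_\sigma$. If $\sigma$ is spanned by a basis $(v_i)$ of $\Lambda_\sigma$,
then $J_\sigma=\prod_i(N(v_i)s+\nu(v_i))^{-1}$.

\begin{lemma}\label{lem:cones}
Assume that for all $\sigma$ the equations $h_\sigma=0$ and $h_\sigma=f_\sigma=0$ define smooth
complete intersections in the torus, possibly empty. Then, for $\ell>1$,
\[
\Zt{\ell}(f|_X,s)_0=\sum_{\sigma\ \ell\text{-divisible}}\chi(U_\sigma)\,J_\sigma .
\]
\end{lemma}

\begin{proof}
Take a regular fan refining the dual fans of $h$ and $f$. By the hypothesis, the strict transforms
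of $X$ and of $X\cap\{f=0\}$ are smooth and transversal to the orbits over the origin. So we get
an embedded resolution, in which the ray with primitive vector $v$ has data $(N(v),\nu(v))$.

The strict transform of $f=0$ has multiplicity $1$ and does not contribute to~\eqref{eq:res}. A
cone $\theta$ of the fan whose relative interior lies in $\sigma$ gives the stratum
$U_\sigma\times(\CC^*)^{\dim\sigma-\dim\theta}$. Hence only the cones with $\dim\theta=\dim\sigma$
count. Their generators are bases of $\Lambda_\sigma$, so they occur in~\eqref{eq:res} exactly
when $\sigma$ is $\ell$-divisible. Their terms add up to $\chi(U_\sigma)J_\sigma$.
\end{proof}

In situation (b), consider the $|S|-1$ differences between the exponents in $S$ and a fixed one of
them, and the $|T|-1$ analogous differences for $T$. Suppose that all these vectors are linearly
independent, and let $\delta_\sigma$ be the gcd of the maximal minors of their matrix. They define
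an isogeny of degree $\delta_\sigma$ from the quotient torus to
$(\CC^*)^{|S|-1}\times(\CC^*)^{|T|-1}$. Up to monomials, $h_\sigma$ and $f_\sigma$ come from affine
linear functions on the first and the second factor, with nonzero coefficients. So the hypothesis
of Lemma~\ref{lem:cones} holds. The zero set of such a function in $(\CC^*)^k$, $k\geq1$, has Euler
characteristic $(-1)^{k-1}$, whence
\begin{equation}\label{eq:chi}
\chi(U_\sigma)=(-1)^{|S|+|T|+1}\delta_\sigma .
\end{equation}

\section{Topological zeta functions for certain surfaces}\label{s2}

We keep the notation of Theorem~\ref{A}, and set
\[
\gamma=z^2+x^2y+y^4,\qquad P=y^d+xy^{d-1}+cx^{d+1}.
\]
Note that $d-1\geq\epsilon+8$. We identify $\CC^3$ with the hypersurface $h=w-\gamma=0$ of
$\CC^4$. Then $f=y^\epsilon w^2+P$, and we are in situation (b) with $\nu^0=(1,1,1,1)$. We write
$v=(v_x,v_y,v_z,v_w)$ in the basis $\be_x,\be_y,\be_z,\be_w$.

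The following two lemmas are proved at the end of the section.

\begin{lemma}\label{lem:iso}
The origin is an isolated singular point of $f=0$. It is the only singular point of this surface
with $xy=0$.
\end{lemma}

\begin{lemma}\label{lem:div}
For every cone $\sigma$ the differences of exponents are linearly independent. If $\sigma$ is
$\ell$-divisible, then $y^d\in T$.
\end{lemma}

\subsection{Proof of Theorem~\ref{A}(1) and (2)}\label{ss:table}
The condition $y^d\in T$ means that $v_x\geq v_y$ and $2v_w\geq(d-\epsilon)v_y$. It implies
$v_w>4v_y$, so $w\notin S$. The minimum of $2v_z$, $2v_x+v_y$ and $4v_y$ must then be attained at
least twice. Set
\[
A=(3,2,4,d-\epsilon),\qquad B=(2,2,3,d-\epsilon).
\]
The cones with $2v_w=(d-\epsilon)v_y$ are the five cones $\theta$ in the table below. For them
$T=\{y^\epsilon w^2,y^d\}$, except that $xy^{d-1}$ also belongs to $T$ for $\langle B\rangle$. The
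other cones are the $\theta^+=\theta+\RR_{>0}\be_w$, for which $y^\epsilon w^2$ is removed from $T$.

On these ten cones $N=dv_y$. The coordinate $v_y$ is even on $\Lambda_\sigma$ if $x^2y\in S$. It
is also even if $y^\epsilon w^2\in T$, because $d-\epsilon$ is odd. So nine of the cones have
$N(\Lambda_\sigma)=2d\ZZ$. The lattice of the remaining one, $\langle A,\be_x\rangle^+$, contains
$(0,1,2,0)$, where $N=d$. This cone is not $\ell$-divisible.

Each of the nine cones is spanned by a basis of its lattice, formed by the displayed vectors and,
for $\theta^+$, by $\be_w$. The function $Ns+\nu$ equals $u$ at $A$ and at $B$, and equals $1$ at
$\be_x,\be_z,\be_w$. Thus $J_{\theta^+}=J_\theta$ in the first four rows. The Euler characteristics
come from~\eqref{eq:chi}. The differences for $S$ are among $(2,1,-2,0)$, $(0,4,-2,0)$ and
$(2,-3,0,0)$, and those for $T$ among $(0,d-\epsilon,0,-2)$ and $(1,-1,0,0)$.
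\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|c|c|}
\hline
\theta&S&\chi(U_\theta)&\chi(U_{\theta^+})&J_\theta\\ \hline
\langle A\rangle&z^2,\ x^2y,\ y^4&4&-2&1/u\\
\langle B\rangle&z^2,\ x^2y&2&-1&1/u\\
\langle A,B\rangle&z^2,\ x^2y&-2&1&1/u^2\\
\langle A,\be_z\rangle&x^2y,\ y^4&-2&1&1/u\\
\langle A,\be_x\rangle&z^2,\ y^4&-2&\text{not counted}&1/u\\ \hline
\end{array}
\]
Lemmas~\ref{lem:cones} and~\ref{lem:div} give
\[
\Zt{\ell}(f,s)_0=\frac{2+1-1-2}{u}-\frac1{u^2}=-\frac1{u^2}.
\]
If $\ell'$ is a multiple of $\ell$, the $\ell'$-divisible cones are the same nine cones when
$\ell'\mid2d$, and there are none otherwise. Hence $\Zt{\ell'}(f,s)_0=O(s^{-2})$. The singularity
is isolated, so every eigenvalue is a zero of $\zeta_f$. Now (1) follows from
Lemma~\ref{lem:inf}.\qed

\subsection{Proofs of the technical lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:div}]
The four exponents of $h$ are linearly independent, and they have equal weights for
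$R_0=(3,2,4,8)$.

Suppose that $w\in S$. Then $v_w\leq4v_y$, so $y^\epsilon w^2$ has weight at most
$(\epsilon+8)v_y\leq(d-1)v_y$. Hence $T\subset\{y^\epsilon w^2,x^{d+1}\}$. These two monomials have
different $R_0$-weights, which gives the independence. Suppose that $w\notin S$. The set $T$ cannot
contain both $y^d$ and $x^{d+1}$, since $xy^{d-1}$ would then have smaller weight. So $T$ contains
at most two monomials of $P$, and their $R_0$-weights differ. As $y^\epsilon w^2$ is the only
remaining monomial involving $w$, the independence follows again.

Assume now that $y^d\notin T$. In each of four cases we exhibit a vector of $\Lambda_\sigma$.
\begin{enumerate}
\item If $w\in S$ and $T=\{y^\epsilon w^2\}$, take $R_0$. Here $N=2\epsilon+16$.
\item If $w\in S$ and $x^{d+1}\in T$, then $(d+1)v_x\leq(d-1)v_y$. So $v_x<v_y$ and $y^4\notin S$.
Take
\[
(2\epsilon+4,\ 2d-6,\ d+2\epsilon+1,\ 2d+4\epsilon+2).
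\]
It gives equal weights to $w$, $z^2$, $x^2y$, and the weight $N=(2\epsilon+4)(d+1)$ to
$y^\epsilon w^2$ and $x^{d+1}$.
\item If $w\notin S$ and $T=\{y^\epsilon w^2\}$, take $\be_w$. Here $N=2$.
\item If $w\notin S$ and $T$ contains $xy^{d-1}$ or $x^{d+1}$, then $v_x<v_y$, since
$y^d\notin T$. So $S=\{z^2,x^2y\}$. Take
\[
(2d-2,\ 2d,\ 3d-2,\ d^2-\epsilon d-1).
\]
It gives equal weights to $z^2$, $x^2y$, and the weight $N=2(d^2-1)$ to $y^\epsilon w^2$,
$xy^{d-1}$ and $x^{d+1}$.
\end{enumerate}
If $d$ is odd, the four values of $N$ are $16$, $4(d+1)$, $2$ and $2(d^2-1)$. They are prime to
$d$, whereas $\ell$ is not. If $d$ is even, they are $18$, $6(d+1)$, $2$ and $2(d^2-1)$. They are
all $\equiv2\bmod4$, whereas $4\mid\ell$. So $\sigma$ is not $\ell$-divisible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:iso}]
We have $f_x=4xy^{\epsilon+1}\gamma+y^{d-1}+c(d+1)x^d$. So a singular point with $xy=0$ has
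$x=y=0$. There $f=z^4$ if $\epsilon=0$, and $f_y=z^4$ if $\epsilon=1$. Thus it is the origin.

Consider a singular point with $xy\neq0$. If $\gamma=0$, then $P=P_x=P_y=0$, which contradicts
$xP_x+yP_y-dP=cx^{d+1}$. Since $f_z=4y^\epsilon z\gamma$, we get $z=0$. With $\delta=x^2+y^3$, the
equations $f=yf_y=0$ become
\[
y^{\epsilon+2}\delta^2=-P,\qquad
y^{\epsilon+2}\delta\,\big((\epsilon+2)\delta+6y^3\big)=-y^{d-1}\big(dy+(d-1)x\big).
\]
Suppose that they hold along an arc through the origin, with $a=\ord x$ and $b=\ord y$. The right
side of the second equation has order greater than $(\epsilon+8)b$. If $2a\neq3b$, its left side
has order at most $(\epsilon+8)b$. Hence $2a=3b$, and both right sides have order $db$. The first
equation gives $\ord\delta=(d-\epsilon-2)b/2>3b$. Then the left side of the second one has order
$(\epsilon+5)b+\ord\delta<db$, a contradiction.
\end{proof}

\subsection{Examples}

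\begin{example}
Let $d=9$. Every $\Lambda_\sigma$ contains a vector with $N\in\{2,16,18,40,160\}$. So
$\Zt{j}(f,s)_0=0$ unless $j$ divides $18$ or $160$. By Lemma~\ref{lem:inf} and Theorem~\ref{A}(1)
with $\ell=6$, the order of each eigenvalue divides $9$ or $160$. The cone
$\langle A,\be_x\rangle^+$ has $\chi(U_\sigma)=2$ and $J_\sigma=2/u$. Hence
$\Zt{9}(f,s)_0=4/u-1/u^2$ and $e_9=2$. Thus the pole $-5/9$ does give an eigenvalue, as the
monodromy conjecture predicts.
\end{example}

\begin{example}\label{ex:wh}
There is also a nonreduced counterexample which is weighted homogeneous, with weights $(3,1,4)$:
\[
g=w^5+w^3z^3,\qquad w=x^2+y^2z.
\]
Apply Lemma~\ref{lem:cones} with $h=w-x^2-y^2z$. Let $R=(3,1,4,6)$ and $R'=(1,1,0,2)$. At these
vectors $Ns+\nu$ equals $u_1=30s+8$ and $u_2=6s+2$. Five of the twelve cones are $6$-divisible:
\[
\begin{array}{|c|ccc|cc|}
\hline
\sigma&\langle R\rangle&\langle R,\be_x\rangle&\langle R,\be_y\rangle&\langle R,R'\rangle&
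\langle R,R',\be_x\rangle\\ \hline
N(\Lambda_\sigma)&30\ZZ&30\ZZ&30\ZZ&6\ZZ&6\ZZ\\
\chi(U_\sigma)J_\sigma&2/u_1&-1/u_1&-1/u_1&-2/(u_1u_2)&4/(u_1u_2)\\ \hline
\end{array}
\]
So $\Zt{6}(g,s)_0=2/(u_1u_2)$, and Lemma~\ref{lem:inf} applies with $\ell=6$.

The reduced surface is singular only along the $y$-axis and the $z$-axis. The transversal types of
$g$ there are $w^3(w^2-x^6)$ and the cube of a node. So all the eigenvalues outside the origin have
order dividing $15$. If $6\mid\ord\lambda$, the $\lambda$-part of the nearby cycles is therefore a
perverse sheaf supported at the origin. It lies in a single degree, so it is detected by
$\zeta_g$, and hence it is zero. Thus the theorem of~\cite{RV} does not extend to weighted
homogeneous polynomials.
\end{example}

\section{Igusa zeta functions for the same surfaces}\label{s3}

\subsection{Proof of Theorem~\ref{A}(3)}
Let $p\equiv1\bmod\ell$ divide neither $c$ nor any $\delta_\sigma$. Then the hypothesis of
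Lemma~\ref{lem:cones} holds over $\FF_p$. The character $\alpha$ comes from $\FF_p^\times$, and we
set $\alpha(0)=0$.

Consider the points of $(p\ZZ_p)^3$ where $(x,y,z,w)$ has order $v\in\sigma$ and angular components
congruent to $\xi\in(\FF_p^\times)^4$. This set is empty unless $h_\sigma(\xi)=0$. In that case it
has measure $p^{-\nu(v)-3}$, by Hensel's lemma. If $f_\sigma(\xi)\neq0$, the integrand on it is
$\alpha(f_\sigma(\xi))p^{-N(v)s}$. If $f_\sigma(\xi)=0$, then $p^{-N(v)}f$ is uniformly distributed
in $p\ZZ_p$, again by Hensel's lemma, and the integral over the set is zero. Therefore
\[
Z_p(f,\alpha,s)_0=p^{-3}\sum_\sigma\Big(\sum_{v\in\sigma\cap\ZZ^4}p^{-N(v)s-\nu(v)}\Big)
\sum_{h_\sigma(\xi)=0}\alpha(f_\sigma(\xi)).
\]
For $v\in\Lambda_\sigma$ and $t\in\FF_p^\times$, the map $\xi\mapsto t^v\xi$ preserves $h_\sigma=0$
and multiplies $f_\sigma$ by $t^{N(v)}$. So only the nine $\ell$-divisible cones of
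\S\ref{ss:table} contribute.

In the first four rows of the table, the lattice points of $\theta^+$ are those of $\theta$
translated by $j\be_w$, $j\geq1$. Since $\sum_{j\geq1}p^{-j}=1/(p-1)$, adding the term of $\theta^+$
amounts to allowing $w=0$ in the character sum of $\theta$. We may allow $w=0$ in the last row too.
Indeed $\alpha^d=\eta$, and the sum of $\eta(y)$ over $z^2+y^4=0$ vanishes.

As $\alpha^2\neq1$, we have $|\mathcal J|=\sqrt p$, and for all $a\in\FF_p$
\[
\sum_{w\in\FF_p}\alpha(y^\epsilon w^2+a)=\alpha(a)\,\eta(-y^\epsilon a)\,\mathcal J .
\]
For $a=y^d$ this equals $\eta(-1)\mathcal J$, because $d+\epsilon$ is odd. For $a=y^d+xy^{d-1}$ it
equals $\eta(-1)\mathcal J\cdot(\alpha\eta)(1+x/y)$. It remains to sum over the zeros of $h_\theta$
in $(\FF_p^\times)^3$. With $Q=1/(p^u-1)$, the result is as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|}
\hline
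\theta&\text{character sum divided by }\eta(-1)\mathcal J&\text{sum over }v\\ \hline
\langle A\rangle&(p-1)(p-2-\eta(-1))&Q\\
\langle B\rangle&-(p-1)&Q\\
\langle A,B\rangle&(p-1)^2&Q^2\\
\langle A,\be_z\rangle&(p-1)^2&Q/(p-1)\\
\langle A,\be_x\rangle&(1+\eta(-1))(p-1)^2&Q/(p-1)\\ \hline
\end{array}
\]
For the first row, the conic $z^2+yx^2=-y^4$ has $p-\eta(-y)$ points for each $y\neq0$. Among these
$p(p-1)$ points, $(1+\eta(-1))(p-1)$ have $x=0$ and $p-1$ have $z=0$. For the second row, $x/y$
takes each nonzero value $p-1$ times, and $\alpha\eta\neq1$. The total is $(p-1)^2(Q+Q^2)$, which
gives (3).\qed

\subsection{Proof of Theorem~\ref{A}(4)}
As $c$ varies, the surfaces $f=0$ form a pencil whose base locus lies in $x=0$. By Bertini's
theorem and Lemma~\ref{lem:iso}, all but finitely many of them are smooth outside the origin. For
such an integer $c$ the same holds modulo almost all $p$. Consider a nonzero residue class in
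$\FF_p^3$. It contributes a constant to $Z_p(f,\alpha,s)$ if $f\neq0$ there. Otherwise it
contributes zero, by Hensel's lemma.\qed

\section{Holomorphy conjecture for weighted Lê-Yomdin surface singularities}\label{s4}

\subsection{The weighted blow-up}
Fix three positive integer weights with gcd $1$ and sum $\kappa$. Let $F=F_m+F_{m+k}+\cdots$ be the
weighted homogeneous decomposition of a germ on $(\CC^3,0)$. The exceptional divisor $E$ of the
weighted blow-up is a weighted projective plane. It contains the weighted tangent cone
$C=\{F_m=0\}$.

A point $q\in E$ is a $\CC^*$-orbit, with a stabilizer $\mu_r$. Take a $\mu_r$-invariant slice to
this orbit with coordinates $(x,y)$, and let $g=g_q$ be the restriction of $F_m$ to it. Near $q$
the blow-up is $\CC^3_{x,y,e}/\mu_r$, where $\mu_r$ acts diagonally, and faithfully on $e$. We have
$E=\{e=0\}$, the volume form is $e^{\kappa-1}dx\,dy\,de$ up to a unit, and $F=e^m(g+e^kb)$. Here
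$b(0)$ is the value of $F_{m+k}$ at the center of the slice. Let $\Sing C$ be the set of $q\in C$
for which $g_q$ is singular.

\begin{defn}\label{def:wly}
The germ $F$ is a \emph{weighted Lê-Yomdin singularity} if $F_{m+k}$ vanishes at no point of
$\Sing C$, see~\cite{ABLM}. The \emph{multiplicity} of $q\in\Sing C$ is that of $g_q$. We call $q$
\emph{dihedral} if $g_q$ has exactly two tangent lines and $\mu_r$ exchanges them. This forces $r$
to be even.
\end{defn}

For such a germ, $\Sing C$ is finite and $F$ has an isolated singularity. Up to units and
equivariant changes of coordinates, $F$ equals $e^m$ outside $C$, equals $e^mx$ on
$C\setminus\Sing C$, and equals $e^m(g+e^k)$ on $\Sing C$. In the last case $r$ divides $m+k$, and
we write
\[
F=\varphi+\tau^n,\qquad\varphi=e^mg,\quad\tau=e^r,\quad n=n_q=(m+k)/r.
\]

The general fibers of $(\varphi,\tau)$ are Milnor fibers of $g$. Let $H_q\neq0$ be their first
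cohomology group. It carries commuting monodromies $T_q$ around $\varphi=0$ and $V_q$ around
$\tau=0$. These are the horizontal and the vertical monodromy of $F_m$ along the orbit $q$. The
operator $B_q=V_qT_q^{n}$ is the monodromy of $\tau$ on the strict transform
$W=\{g+e^k=0\}/\mu_r$.

\subsection{The characteristic polynomial}
Let $P_r$ be the set of points of $E\setminus C$ with stabilizer $\mu_r$.

\begin{lemma}\label{lem:zeta}
We have
\[
\zeta_F(t)=\zeta_{F_m}(t)\prod_{q\in\Sing C}\det(1-t^{n_q}B_q),\qquad
\zeta_{F_m}(t)=\prod_r(1-t^{m/r})^{\chi(P_r)}.
\]
\end{lemma}

\begin{proof}
The second formula holds because $E\setminus C$ is the quotient of $\{F_m=1\}$ by its monodromy.
By~\cite{GLM}, $\zeta_F$ is the multiplicative integral over $E$, with respect to $\chi$, of the
local monodromy zeta functions. These are $1-t^{m/r}$ on $P_r$ and $1$ on $C\setminus\Sing C$.

At $q\in\Sing C$, the function $\tau$ maps the Milnor fiber $\{\varphi+\tau^n=\delta\}$ onto an
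annulus. Its fibers are Milnor fibers of $g$, except for $n$ contractible ones over the roots of
$\tau^n=\delta$. So $H^0$ and $H^1$ are those of the annulus, and their factors cancel. Moreover
$H^2=H_q^{\oplus n}$, with one summand for each arc between consecutive roots. The monodromy
rotates the annulus by $2\pi/n$ and permutes the summands cyclically. During its $n$-th iterate
$\tau$ turns once and $\varphi$ turns $n$ times, so this iterate acts by $B_q$.
\end{proof}

The next lemma controls the cancellations in this product.

\begin{lemma}\label{lem:nocancel}
Let $q\in\Sing C$ with $n_q\geq3$. If $B_q$ has an eigenvalue of order $j$, then $F$ has an
eigenvalue of order $n_qj$.
\end{lemma}

\begin{proof}
For $\lambda\neq1$ and $q'\in\Sing C$, let $G_{q'}(\lambda)$ be the generalized eigenspace of
$B_{q'}$ for $\lambda^{n_{q'}}$. It contains
\[
K_{q'}(\lambda)=\ker(V_{q'}-1)\cap\ker(T_{q'}-\lambda).
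\]
The critical locus of $F_m$ is a curve. Hence $H^1$ of its Milnor fiber injects, compatibly with
the monodromy, into $\bigoplus_{q'}\ker(V_{q'}-1)$, see~\cite{S2,DS}. The monodromy of $F_m$ is
semisimple, so the multiplicity of $\lambda$ in this $H^1$ is at most $\sum\dim K_{q'}(\lambda)$.
By Lemma~\ref{lem:zeta}, the multiplicity of $\lambda$ as an eigenvalue of $F$ is at least
\[
\sum_{q'}\big(\dim G_{q'}(\lambda)-\dim K_{q'}(\lambda)\big).
\]
Since $n_q\geq3$, the given eigenvalue of $B_q$ has two distinct $n_q$-th roots $\lambda,\lambda'$
of order $n_qj$. If neither were an eigenvalue of $F$, we would have
$K_q(\lambda)=G_q(\lambda)=G_q(\lambda')=K_q(\lambda')\neq0$. This is absurd.
\end{proof}

The following local statement is proved in \S\ref{ss:local}.

\begin{lemma}\label{lem:local}
Let $q\in\Sing C$, and suppose that $\ell\nmid n_q\ord\beta$ for every eigenvalue $\beta$ of $B_q$.
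Then $Z^{(\ell)}_q=0$, unless $4\mid\ell$ and $q$ is dihedral of multiplicity divisible by $4$.
\end{lemma}

\subsection{Proof of Theorem~\ref{B}}
For $q\in\Sing C$, the polynomial $F_{m+k}$ contains a monomial in the coordinates which do not
vanish at $q$. Their weights are multiples of $r$, so $F$ has multiplicity at most $n_q$. If some
$n_q\leq2$, then $F$ is smooth or is equivalent to $z^2+G(x,y)$. For these germs the conjecture
holds by~\cite[Theorem 6.20]{AGGL}.

Assume that all $n_q\geq3$. By Lemma~\ref{lem:nocancel}, the hypothesis of Lemma~\ref{lem:local}
holds at every $q\in\Sing C$. So $Z_q^{(\ell)}=0$ there. Moreover no root of
$\det(1-t^{n_q}B_q)$ has order divisible by $\ell$. By Lemma~\ref{lem:zeta} the same is true for
the zeros and poles of $\zeta_{F_m}$. Descending induction on $m/r$ now gives $\chi(P_r)=0$
whenever $\ell\mid m/r$.

By Lemma~\ref{lem:cones}, $Z_q^{(\ell)}=0$ on $C\setminus\Sing C$. On $P_r$ it equals
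$r/(ms+\kappa)$ if $\ell\mid m/r$, and it vanishes otherwise. Then~\eqref{eq:strat} gives
$\Zt{\ell}(F,s)_0=0$.\qed

\subsection{Proof of Lemma~\ref{lem:local}}\label{ss:local}
Since $H_q\neq0$, we have $\ell\nmid n$. Suppose first that $g$ is a node and $q$ is not dihedral.
Then $g=xy$ in semi-invariant coordinates. The lattice of $\CC^3/\mu_r$ contains a vector with
$v_e=1/r$ and $v_x+v_y=k/r$. It lies in every $\Lambda_\sigma$ and has $N=n$. So $Z_q^{(\ell)}=0$
by Lemma~\ref{lem:cones}. We exclude this case from now on.

\smallskip
\emph{Step 1: a toroidal model.} Take the minimal embedded resolution of $g$. Contract all its
exceptional curves, except the branching components and, if $q$ is dihedral, the first exceptional
curve $D_1$. For a node, take the blow-up of the origin. We get a surface $\Sigma$ with cyclic
quotient singularities, on which $\mu_r$ acts. In the local uniformizing charts, $g$ is a monomial.

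No element of $\mu_r$ exchanges two branches of the total transform at a point of $\Sigma$. Indeed,
it would reverse a chain of the dual graph. Since $D_1$ is invariant, it would be the middle vertex
of this chain. Then $q$ would be dihedral, and $D_1$ would not have been contracted.

Therefore $(\Sigma\times\CC_e)/\mu_r$ is, at each point over $q$, a quotient of $\CC^3$ by a finite
diagonal group. Up to units, the volume form is monomial and $F=e^m(x^iy^j+e^k)$, where $i>0$ and
$\{x=0\}$ corresponds to an exceptional curve $D$ of $\Sigma$. The primitive lattice vector with
$iv_x=kv_e>0$ and $v_y=0$ lies in every $\Lambda_\sigma$. It has $N=np_D$, where $p_D=rv_e$ is the
order of $\tau$ along the curves over $D$ in the normalized strict transform of $W$. By
Lemma~\ref{lem:cones} and~\eqref{eq:strat}, it suffices to show that $\ell\nmid np_D$ for all $D$.

\smallskip
\emph{Step 2: branching components.} The Milnor fiber of $\tau$ on $W$ is a Milnor fiber of $g$. It
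consists of pieces $M_D$, lying over the curves $D$ and joined by annuli. The monodromy of $\tau$
can be chosen periodic on each $M_D$, with all but finitely many points of exact period $p_D$. Let
$j\,e_j(D)$ be the Euler characteristic of the set of points of exact period $j$. Then
\begin{equation}\label{eq:B}
\det(1-tB_q)=(1-t)\prod_D\prod_{j\mid p_D}(1-t^j)^{-e_j(D)}.
\end{equation}
If $D$ is branching, then $\chi(M_D)<0$, because $D$ carries at most two bamboos and their
determinants are coprime. In the dihedral case $\chi(M_{D_1})=0$. Also $e_j(D)\geq0$ for $j<p_D$.
So either $e_{p_D}(D)<0$ or all the $e_j(D)$ vanish, and the former holds if $D$ is branching.

Given a branching component $D$, choose $D'$ with $e_{p_{D'}}(D')<0$ and $p_D\mid p_{D'}$, and with
$p_{D'}$ as large as possible. No factor of~\eqref{eq:B} with negative exponent vanishes at a root
of unity of order $p_{D'}$. Hence $B_q$ has an eigenvalue of this order, and $\ell\nmid np_D$.

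\smallskip
\emph{Step 3: the curve $D_1$ at a dihedral point.} In suitable diagonal coordinates, the tangent
cone of $g$ is $(x^2-y^2)^a$, and a generator of $\mu_r$ has opposite eigenvalues on $x$ and $y$.
The piece $M_{D_1}$ is a level set of $(x^2-y^2)^a$, that is, a union of $a$ annuli. The monodromy
of $\tau$ acts on it by $(x,y)\mapsto(\xi x,-\xi y)$, with $\xi^{2a}=1$.

Let $j$ be the common period of the $2a$ boundary circles. It is even, because the two tangent
lines are exchanged. The $j$-th iterate is the scalar $\xi^j$, and it preserves each annulus, so
$\xi^j=\pm1$. Thus $p_{D_1}\in\{j,2j\}$. If $a$ is odd, then $p_{D_1}=j$, since $(\xi^j)^a=1$.

If $g$ is a node, then $j=2$ and $B_q=-1$. Otherwise these circles are joined by annuli to boundary
circles of pieces over branching components $D$, so $j\mid p_D$. In both cases $\ell\nmid nj$.
Hence $\ell\mid np_{D_1}$ is possible only if $a$ is even and $\ell\mid2nj$. As $j$ is even, this
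forces $4\mid\ell$, and the multiplicity $2a$ is divisible by $4$.\qed

\section{Lê-Yomdin singularities and suspensions in higher dimension}\label{s5}

\begin{proof}[Proof of Corollary~\ref{C}]
Call a polynomial $f$ an \emph{$\ell$-counterexample} if it has an isolated singularity at $0$, no
eigenvalue at $0$ has order divisible by $\ell$, and $\Zt{\ell}(f,s)_0\neq0$.

Let $f$ have an isolated singularity at $0\in\CC^n$, and add to it a general form of large degree
$m$. By finite determinacy and Bertini's theorem, the homogenization $F_m(x_0,\dots,x_n)$ defines a
hypersurface of $\PP^n$ with a single singular point, which is equivalent to $f$. Then
$F=F_m+x_0^{m+k}$ is a $k$-Lê-Yomdin singularity in $n+1$ variables.

By~\cite{GLM}, each eigenvalue $\lambda$ of $F$ satisfies $\lambda^m=1$ or $\lambda^{m+k}=\mu^k$
for an eigenvalue $\mu$ of $f$. Suppose that $\ell\nmid m$ and $\gcd(\ell,m+k)=1$, and set
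$s'=((m+k)s+n+1)/k$. Then~\cite[Theorem 7.4(v)]{AGGL} gives
\[
\Zt{\ell}(F,s)_0=
\begin{cases}
-\Zt{\ell}(f,s')_0&\text{if }k=1,\\
-2\Zt{4}(f,s')_0&\text{if }k=\ell=2.
\end{cases}
\]
For even $\ell\geq4$, take $k=1$ and $m\equiv-2\bmod\ell$. If $f$ is an $\ell$-counterexample, then
so is $F$. We conclude by induction on $n$, starting from Theorem~\ref{A}.

For $\ell=2$, take a $4$-counterexample $f$, with $k=2$ and $m$ odd. Every $\mu^2$ has odd order,
so all the eigenvalues of $F$ have odd order, while $\Zt{2}(F,s)_0\neq0$.

Finally, let $f$ be a $4$-counterexample in three variables. The eigenvalues of $f+w^2$ are the
opposites of those of $f$, so none has order divisible by $4$. On the other hand
$\Zt{4}(f+w^2,s)_0=-\Zt{4}(f,s+\frac12)_0\neq0$, by~\cite[Lemma 6.13]{AGGL}.
\end{proof}

\section{Comparison with previous works}\label{s6}

\subsection{Previous works on zeta functions}
The tools of \S\ref{s1} and \S\ref{s3} are classical. Lemma~\ref{lem:cones} is the Newton
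polyhedron formula of~\cite[\S5]{DL1}, adapted to complete intersections which are nondegenerate in
the sense of Khovanskii~\cite{K}. The $p$-adic sum over cones follows~\cite{DH}. Re-embedding a
singularity in order to resolve it by a toric map is an idea of Goldin and Teissier~\cite{GT}. Our
polynomials are degenerate in $\CC^3$, so there is no conflict with~\cite{CIL}.
Lemma~\ref{lem:inf} is a topological analogue of Denef's relation between the degree of the Igusa
zeta function and the monodromy~\cite{D2}.

\subsection{Previous works on Lê-Yomdin singularities}
Stratifying the exceptional divisor and reducing to binomials is the strategy of~\cite{ACLM,AGGL}.
Lemma~\ref{lem:zeta} is a weighted form of the formulas in~\cite{S1,GLM}. In~\cite{AGGL} the
cancellations between global and local factors are controlled with Kashiwara's classification of
pencils on $\PP^2$. Lemma~\ref{lem:nocancel} replaces this classification and works for all
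weights. Its use of two roots of the same order parallels the role of the condition $k\geq3$
in~\cite{DV}.

\subsection{Cases left open}
The topological conjecture holds for surfaces of multiplicity $2$ by~\cite{AGGL}, and it fails in
multiplicity $4$ by Theorem~\ref{A}. We do not settle multiplicity $3$. In three variables we do
not settle the orders $\ell=2$ and $\ell$ odd. Finally, we do not know whether the assumption on
dihedral points in Theorem~\ref{B} can be removed. Exchanged tangent lines do matter for
nonreduced cones: the $z$-axis in Example~\ref{ex:wh} is of this kind.

\begin{thebibliography}{99}

\bibitem{AC} N.~A'Campo, \emph{La fonction zêta d'une monodromie}, Comment. Math. Helv.
\textbf{50} (1975), 233--248.

\bibitem{ACLM} E.~Artal Bartolo, Pi.~Cassou-Noguès, I.~Luengo and A.~Melle Hernández,
\emph{Monodromy conjecture for some surface singularities}, Ann. Sci. École Norm. Sup. (4)
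\textbf{35} (2002), 605--640.

\bibitem{ABLM} E.~Artal Bartolo, J.~Fernández de Bobadilla, I.~Luengo and A.~Melle Hernández,
\emph{Milnor number of weighted-Lê-Yomdin singularities}, Int. Math. Res. Not. (2010), 4301--4318.

\bibitem{AGGL} E.~Artal Bartolo, P.~D. González Pérez, M.~González Villa and E.~León Cardenal,
\emph{Denef-Loeser zeta functions of suspensions and Lê-Yomdin singularities}, arXiv:2604.24523.

\bibitem{CIL} W.~Castryck, D.~Ibadula and A.~Lemahieu, \emph{The holomorphy conjecture for
nondegenerate surface singularities}, Nagoya Math. J. \textbf{227} (2017), 160--188.

\bibitem{D1} J.~Denef, \emph{Report on Igusa's local zeta function}, Séminaire Bourbaki, Exp.~741,
Astérisque \textbf{201--203} (1991), 359--386.

\bibitem{D2} J.~Denef, \emph{Degree of local zeta functions and monodromy}, Compositio Math.
\textbf{89} (1993), 207--216.

\bibitem{DH} J.~Denef and K.~Hoornaert, \emph{Newton polyhedra and Igusa's local zeta function},
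J. Number Theory \textbf{89} (2001), 31--64.

\bibitem{DL1} J.~Denef and F.~Loeser, \emph{Caractéristiques d'Euler-Poincaré, fonctions zêta
locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992), 705--720.

\bibitem{DL2} J.~Denef and F.~Loeser, \emph{Motivic Igusa zeta functions}, J. Algebraic Geom.
\textbf{7} (1998), 505--537.

\bibitem{DV} J.~Denef and W.~Veys, \emph{On the holomorphy conjecture for Igusa's local zeta
function}, Proc. Amer. Math. Soc. \textbf{123} (1995), 2981--2988.

\bibitem{DS} A.~Dimca and M.~Saito, \emph{Some consequences of perversity of vanishing cycles},
Ann. Inst. Fourier \textbf{54} (2004), 1769--1792.

\bibitem{GT} R.~Goldin and B.~Teissier, \emph{Resolving singularities of plane analytic branches
with one toric morphism}, in: Resolution of singularities, Progr. Math. \textbf{181}, Birkhäuser,
2000, 315--340.

\bibitem{GLM} S.~M. Gusein-Zade, I.~Luengo and A.~Melle Hernández, \emph{Partial resolutions and
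the zeta-function of a singularity}, Comment. Math. Helv. \textbf{72} (1997), 244--256.

\bibitem{K} A.~G. Khovanskii, \emph{Newton polyhedra and toroidal varieties}, Funct. Anal. Appl.
\textbf{11} (1977), 289--296.

\bibitem{LV} A.~Lemahieu and W.~Veys, \emph{Zeta functions and monodromy for surfaces that are
general for a toric idealistic cluster}, Int. Math. Res. Not. (2009), 11--62.

\bibitem{RV} B.~Rodrigues and W.~Veys, \emph{Holomorphy of Igusa's and topological zeta functions
for homogeneous polynomials}, Pacific J. Math. \textbf{201} (2001), 429--440.

\bibitem{S1} D.~Siersma, \emph{The monodromy of a series of hypersurface singularities}, Comment.
Math. Helv. \textbf{65} (1990), 181--197.

\bibitem{S2} D.~Siersma, \emph{Variation mappings on singularities with a $1$-dimensional critical
locus}, Topology \textbf{30} (1991), 445--469.

\bibitem{V1} W.~Veys, \emph{Holomorphy of local zeta functions for curves}, Math. Ann.
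\textbf{295} (1993), 635--641.

\bibitem{V2} W.~Veys, \emph{Zeta functions and ``Kontsevich invariants'' on singular varieties},
Canad. J. Math. \textbf{53} (2001), 834--865.

\end{thebibliography}
\end{document}
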